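\documentclass[11pt]{article}

\usepackage[english]{babel}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ro}{\mathrm{Ro}}
\newcommand{\un}{\underline}
\newcommand{\np}{\nabla^{\perp}}
\newcommand{\ns}{\nabla^{\sigma}}
\newcommand{\dz}{\partial_z}
\newcommand{\sn}[1]{\llbracket #1\rrbracket}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\def\epsilon{\varepsilon}

\begin{document}
\title{\textbf{Long time existence and geostrophic adjustment\\ for rotating water waves}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the three dimensional free surface Euler equations with gravity and Coriolis force over a flat bottom. Let $\epsilon$ be the nonlinearity parameter. We prove that, for smooth data of any size and for any $T>0$, the solution exists up to time $T/\epsilon$ if the Rossby number is small enough. On this interval it is the sum of dispersing linear waves, of a solution of the quasi-geostrophic equation, and of a small error. The data need not be balanced, symmetric or irrotational, and the estimates are uniform in the shallowness parameter. The main obstacle is that inertial waves build inviscid boundary layers, so that the usual Sobolev norms are not uniformly bounded. In shallow water we also show that the vertical shear obeys the Young--Ben Jelloul equation.
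\end{abstract}

\section{Introduction}

\subsection{Presentation of the problem}

A rapidly rotating layer of water is expected to behave in a simple way. Waves carry away a part of any initial disturbance. What stays behind is a columnar flow in geostrophic balance, which evolves slowly according to the quasi-geostrophic equation. This is Rossby's geostrophic adjustment (see \cite{Pedlosky}, and \cite{RZB,Reznik14} for formal expansions). Our purpose is to prove it for the free surface Euler equations.

\medskip
The first difficulty is the time of existence. Building on the work of A. Castro and D. Lannes \cite{CL}, B. Melinand \cite{Mel} solved the water waves equations with Coriolis force uniformly in the shallowness parameter, and justified the rotating shallow water equations (see also \cite{Mel2} for long wave models). Over a flat bottom his existence time is of order $1/\max(\epsilon,\epsilon/\Ro)$, where $\Ro$ is the Rossby number. For small $\Ro$ this is a bounded number of rotation periods, whereas the balanced flow moves on the longer scale $1/\epsilon$. Recent large time results for water waves concern fluids without rotation \cite{Fradin,FM,GP}. In particular, D. Ginsberg and F. Pusateri \cite{GP} reach, in three dimensions, a time which is almost the inverse of the size of the vorticity.

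Fast rotation limits are much better understood when there is no free surface. For the Euler equations we refer to \cite{BMN} on the torus, to \cite{CDGG,Dutrifoy,KLT} in $\R^3$, and to \cite{GPW,RT} for small global solutions in $\R^3$. The quasi-geostrophic equation has been derived from the shallow water and compressible Euler equations \cite{Schochet,EM,FLM,DDM}. We know of no published derivation from the free surface Euler equations.

\medskip
The proof has three parts. Section \ref{s:lin} describes the linear waves. Section \ref{s:est} shows that one low order norm controls the whole solution up to time $T/\epsilon$. In Section \ref{s:qg} we derive the quasi-geostrophic equation and use it to bound this norm.

\medskip
Let $H$ be the depth at rest, $L_0$ the horizontal scale, $a$ the amplitude of the surface, $g$ the gravity and $f_0$ the Coriolis frequency. As in \cite{Mel}, the parameters are
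\[
\epsilon=\frac aH,\qquad \mu=\frac{H^2}{L_0^2},\qquad \Ro=\frac{a}{f_0L_0}\sqrt{\frac gH},
\]
and we assume that
\begin{equation}\label{param}
0<\mu\le1,\qquad 0<\epsilon\le\Ro .
\end{equation}
We write $\delta=\sqrt\mu$, $\rho=\Ro$ and $f=\epsilon/\rho\in(0,1]$. The fluid fills $\{X\in\R^2,\ 0<z<h\}$, where $h=1+\epsilon\zeta(t,X)$. Its horizontal velocity is $V$ and its vertical velocity is $w$ (that of \cite{Mel} divided by $\mu$). We set $u=(V,\delta w)$, and $p$ is the deviation of the pressure from its value at rest.

All the unknowns are pulled back to the strip $\cS=\R^2\times(0,1)$ by $(X,z)\mapsto(X,z+\sigma)$, with $\sigma=\epsilon z\zeta$. The physical derivatives become the commuting operators $\partial_i^\sigma=\partial_i-h^{-1}(\partial_i\sigma)\dz$, $i\in\{t,1,2,z\}$. We put
\[
\nabla=(\partial_1,\partial_2),\quad \ns=(\partial^\sigma_1,\partial^\sigma_2),\quad \nabla_\delta=(\nabla,\delta^{-1}\dz),\quad \ns_\delta=(\ns,\delta^{-1}\dz^\sigma).
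\]
We denote by $\un g$, $g_b$ and $\overline g$ the trace of a function $g$ at $z=1$, its trace at $z=0$ and its vertical mean. Finally $JV=V^\perp=(-V_2,V_1)$. The water waves equations are
\begin{equation}\label{ww}
\left\{\begin{aligned}
&\partial_t^\sigma u+\epsilon\,u\cdot\ns_\delta u+f(V^\perp,0)+\ns_\delta p=0,\qquad \ns_\delta\cdot u=0\quad\text{in }\cS,\\
&\partial_t\zeta+\epsilon\un V\cdot\nabla\zeta=\un w,\qquad \un p=\zeta,\qquad w_b=0 .
\end{aligned}\right.
\end{equation}
The vorticity is $(S^\perp,\omega)$, where the \emph{shear} $S$ and the vertical vorticity $\omega$ are
\[
S=\delta^{-1}\dz^\sigma V-\delta\ns w,\qquad \omega=(\ns)^\perp\cdot V .
\]
We consider initial data $(\zeta^0,u^0)$ such that $\ns_\delta\cdot u^0=0$, $w^0_b=0$ and
\begin{equation}\label{data}
|\zeta^0|_{H^N(\R^2)}+\|u^0\|_{H^N(\cS)}+\|S^0\|_{H^{N-1}(\cS)}\le M .
\end{equation}
This is the scaling of the vorticity used in \cite{CL,Mel}. For fixed $\mu$ it allows all data in $H^N$.

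\subsection{Main result}

In the slow time $\tau=\epsilon t$, the quasi-geostrophic equation reads
\begin{equation}\label{qg}
\partial_\tau q+v\cdot\nabla q=0,\quad v=\np\psi,\quad q=\Delta\psi-f^2\psi,\qquad q_{|\tau=0}=\np\cdot(h^0\overline{V^0})-f\zeta^0 .
\end{equation}
Its solution is global (Lemma \ref{l:qg}). We write $H^{s,0}=L^2(0,1;H^s(\R^2))$.

\begin{thm}\label{main}
Let $N\ge40$ be an integer and let $M,T>0$. There exist $\rho_0,C>0$, depending only on $N,M,T$, such that the following holds under \eqref{param} and \eqref{data} whenever $\Ro\le\rho_0$.

\smallskip\noindent
(i) System \eqref{ww} has a unique solution in $L^\infty(0,T/\epsilon;H^N(\R^2)\times H^N(\cS))$, and
\[
\sup_{t\le T/\epsilon}\big(|\zeta|_{H^N}+\|u\|_{H^{N,0}}+\|S\|_{H^{N-2,0}}\big)+\epsilon\int_0^{T/\epsilon}\|\nabla_\delta u\|_{L^\infty}\,dt\le C .
\]
(ii) The flow adjusts to the solution of \eqref{qg}:
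\begin{gather*}
\sup_{t\le T/\epsilon}\big|\np\cdot(h\overline V)-f\zeta-q(\epsilon t)\big|_{H^{N-11}}\le C\,\Ro^{1/18},\\
\epsilon\int_0^{T/\epsilon}\big\|(\zeta,V,\delta w)(t)-(f\psi,\np\psi,0)(\epsilon t)\big\|_{L^\infty}\,dt\le C\,\Ro^{1/18}.
\end{gather*}
(iii) If moreover $\mu\le M\Ro$, then $\sup_{t\le T/\epsilon}\|S(t)-e^{-ftJ}A(\epsilon t)\|_{L^2}\le C\,\Ro^{1/18}$, where
\begin{equation}\label{ybj}
\partial_\tau A+v\cdot\nabla A+\frac12(\Delta\psi)A^\perp+\frac{\mu}{2\Ro}\,\mathsf G\Delta A^\perp=0,\qquad A_{|\tau=0}=S^0,
\end{equation}
and $\mathsf G$ is the inverse of $-\dz^2$ on $(0,1)$ with Dirichlet conditions.
\end{thm}

Theorem \ref{full} completes (ii) by an approximation that includes the waves and is uniform in time. Equation \eqref{ybj} is, for a homogeneous fluid, the model of near-inertial waves proposed by W. Young and M. Ben Jelloul \cite{YBJ}.

The Rossby number is the only small parameter, and the limit is uniform in $\mu$ and $f$. For instance, take $\mu=f=1$. Then every smooth perturbation of size $\epsilon$ of the rest state, with a vorticity of the same size, has a lifespan $T_\epsilon$ such that $\epsilon T_\epsilon\to\infty$. Thus rotation carries the solution beyond the time scale of vortex stretching. We do not treat the topography and the surface pressure allowed in \cite{Mel}, and the numbers $40$ and $1/18$ have not been optimized.

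\begin{remark}\label{r:layer}
Theorem \ref{main} cannot come from uniform bounds in $H^N(\cS)$. Fix $\mu$ and assume that $|S^0_b|_{L^\infty}$ is bounded from below. By \eqref{Sb} below, $|(\dz V)_b|_{L^\infty}$ stays bounded from below on $[0,T/\epsilon]$. By (ii), however, $V$ is close in time average to a field independent of $z$. By interpolation, $\sup_t\|\dz^2V\|_{H^{2,0}}\to\infty$ as $\Ro\to0$. Wave boundary layers of this kind were described formally, in a stratified fluid, by G. Reznik \cite{Reznik17}.
\end{remark}

The use of dispersion to extend the lifespan follows \cite{CDGG,Dutrifoy}, and Alinhac's good unknowns are used as in \cite{MR,CL}. The new arguments deal with the boundary layers, whose thickness is $1/K$ with
\begin{equation}\label{K}
K=\max(1,\delta\rho^{-1/2}),\qquad\text{so that}\quad K\le\rho^{-1/2},\quad \delta/K\le\rho^{1/2},\quad f\delta^2\le\epsilon K^2 .
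\end{equation}
First, rotation limits the vertical displacements to $O(\rho)$. Differentiating along almost material surfaces, we can therefore work with the very weak normal derivative $\rho\dz$. Second, the Coriolis term in the vorticity estimate is a time derivative up to $O(\epsilon)$. Third, each boundary carries a quantity which solves a transport equation without large forcing. Lifting these two quantities gives $\dz S=O(K^{1/2})$ in $L^2$. Finally, a Strichartz estimate for each vertical mode recovers exactly this loss and gives the Lipschitz bound.

\subsection{Notations}

\noindent - $\partial^\gamma$, $\gamma\in\mathbb N^2$, is a horizontal derivative and $D=-i\nabla$. On $\R^2$ or $\cS$, $(\cdot,\cdot)$ is the $L^2$ scalar product and $(g,g')_s=\sum_{|\gamma|\le s}(\partial^\gamma g,\partial^\gamma g')$.

\smallskip\noindent - $Z=(\partial_1,\partial_2,\rho\dz)$, and for an integer $s$,
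\[
\|g\|_s=\sum_{|\beta|\le s}\|Z^\beta g\|_{L^2(\cS)},\qquad \sn g_s=\sum_{|\beta|\le s}\sup_z|Z^\beta g(\cdot,z)|_{L^2(\R^2)} .
\]
The product and trace rules for these norms are in Appendix \ref{app}. We use them freely.

\smallskip\noindent - $\mathcal Ig=\int_0^z(g-\overline g)$. This function vanishes at $z=0$ and $z=1$.

\smallskip\noindent - $G_h$ and $G_v$ are the horizontal and vertical parts of a vector field $G$.

\smallskip\noindent - We work on an interval $[0,t_*]$ with $t_*\le T/\epsilon$, and $\av a=\epsilon\int_0^{t_*}a(t)\,dt$.

\smallskip\noindent - $N_1=N-10$ and $N_2=N-16$. Constants never depend on $\epsilon$, $\mu$, $\rho$ or $t_*$.

\section{The linear problem}\label{s:lin}

\subsection{Normal modes}

Let $\mathcal H$ be the closed subspace of $L^2(\R^2)\times L^2(\cS)^3$ formed by the $U=(\zeta,V,\delta w)$ with $w=-\int_0^z\nabla\cdot V$, and let $\mathbb P$ be the orthogonal projector on it. The linearized equations
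\[
\partial_t\zeta=\un w,\qquad \partial_tu+f(V^\perp,0)+\nabla_\delta p=0,\qquad \un p=\zeta
\]
are written $\partial_tU=LU$, where
\[
(LU,U')=(\un w,\zeta')-(\zeta,\un w')-f(V^\perp,V')\qquad\text{for } U'\in\mathcal H .
\]
At each horizontal frequency $\xi\ne0$ this defines a bounded skew-adjoint operator $L_\xi$ on the fiber $\mathcal H_\xi$. We put $k=|\xi|$. The geostrophic states are the $(f\psi,\np\psi,0)$ with $\psi=\psi(X)$. The orthogonal projector on them is
\[
\Pi(g,G)=(f\psi,\np\psi,0),\qquad (\Delta-f^2)\psi=\np\cdot\overline{G_h}-fg .
\]

\begin{prop}\label{p:modes}
The kernel of $L_\xi$ consists of the geostrophic states. Its orthogonal has an orthonormal basis $(e_n^\pm)_{n\ge0}$ with $L_\xi e_n^\pm=\mp i\lambda_n(k)e_n^\pm$ and $0<\lambda_n\le1+k$. The $\lambda_n$ are monotone and
\begin{equation}\label{group}
|\lambda_n'(k)|\ge c\,\nu_n\,k(1+k)^{-3},\qquad \nu_0=1,\quad \nu_n=f\delta^2/n^2\ \ (n\ge1).
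\end{equation}
Write $e_n^\pm=(\un{\mathsf p}_n,\mathsf V_n,\delta\mathsf w_n)$, where $\mathsf p_n$ is the associated pressure. Then
\begin{equation}\label{e0}
|\un{\mathsf p}_0|+|\mathsf V_0|+\delta^{-1}|\dz\mathsf V_0|+|\mathsf w_0|+|\dz\mathsf w_0|\le C(1+k)^2 .
\end{equation}
For $n\ge1$ there is $m_n(k)\in(n\pi-\frac\pi2,n\pi)$ such that $n\pi-m_n\le\delta^2/m_n$ and
\begin{equation}\label{en}
\mathsf V_n=O(1)\cos m_nz,\qquad \mathsf w_n=O(k/n)\sin m_nz,\qquad \mathsf p_n=O(f\delta^2k/n^2)\cos m_nz,
\end{equation}
with coefficients independent of $z$.
\end{prop}

\begin{proof}
Parametrize $\mathcal H_\xi$ by $(\zeta,V)$. Since $V\mapsto w$ is compact, $L_\xi$ is a compact perturbation of $(\zeta,V)\mapsto(0,-fJV)$. Hence $L_\xi^2+f^2$ is compact and self-adjoint, and $L_\xi$ has an orthonormal basis of eigenvectors.

Let $-i\lambda$ be an eigenvalue and write $kV=a\xi+b\xi^\perp$. Then
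\[
-i\lambda a-fb+ikp=0,\quad i\lambda b=fa,\quad \dz p=i\lambda\delta^2w,\quad \dz w=-ika,\quad w_b=0,\quad \un w=-i\lambda\un p .
\]
The value $\lambda=0$ gives the geostrophic state. Otherwise $k\lambda p=(\lambda^2-f^2)a$. This excludes $\lambda^2=f^2$ and gives
\[
\dz^2p=\frac{\delta^2k^2\lambda^2}{\lambda^2-f^2}\,p,\qquad (\dz p)_b=0,\qquad \un{\dz p}=\delta^2\lambda^2\un p .
\]
By symmetry we take $\lambda>0$.

\emph{Surface waves: $\lambda>f$.} Here $p$ and $V$ are multiples of $\cosh mz$, with $m\tanh m=\delta^2\lambda^2$ and $k^2=(\lambda^2-f^2)\,m\coth m$. As a function of $m\tanh m$, the quantity $m\coth m\ge1$ is increasing and has a bounded derivative. So $k$ increases from $0$ to $\infty$ with $\lambda$, we have $\lambda^2\le f^2+k^2$, and $k\,dk/d\lambda\le C\lambda(1+\lambda^2)$. This proves \eqref{group} for $n=0$. From $m^2=\delta^2k^2+\delta^2f^2m\coth m$ we get $m\le C\delta(1+k)$. The normalization gives $\sup|\mathsf V_0|^2\le C(1+m)$, and \eqref{e0} follows.

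\emph{Inertial waves: $\lambda<f$.} Here $p$ and $V$ are multiples of $\cos mz$, with
\begin{equation}\label{disp}
m\tan m=-\delta^2\lambda^2,\qquad \delta^2k^2=m^2(f^2/\lambda^2-1).
\end{equation}
The positive roots of the first equation lie in the intervals $(n\pi-\frac\pi2,n\pi)$, $n\ge1$, where $(m\tan m)'\ge m/2$. There is one root in each of them. It decreases with $\lambda$, and satisfies $|dm/d\lambda|\le4\delta^2\lambda/m$ and $n\pi-m\le\delta^2/m$. Thus $k$ decreases from $\infty$ to $0$ on $(0,f)$, and $\delta^2k|dk/d\lambda|\le Cm^2f^2/\lambda^3$. Since $\lambda\ge f/(1+k)$, we obtain \eqref{group}. For $a=\cos mz$ we have
\[
b=-i(f/\lambda)\cos mz,\qquad w=-i(k/m)\sin mz,\qquad p=-\lambda\delta^2km^{-2}\cos mz .
\]
The norm of this eigenvector is at least $cf/\lambda$, which gives \eqref{en}.
\end{proof}

From now on we omit the sign $\pm$, and sums over $n$ include both signs. For $G=(g,G_h,G_v)$ in $L^2(\R^2)\times L^2(\cS)^3$, let $c_n[G]$ be the function of $X$ whose Fourier transform is $(\widehat G(\xi),e_n(\xi))$. Missing components of $G$ are taken to be zero. Bessel's inequality gives $\sum|c_n[G]|_{H^s}^2\le\|G\|_{H^{s,0}}^2$. To measure the decay in $n$ we introduce
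\begin{gather*}
\varpi_n=\delta^{-1}\min\big(n(n/K)^{2/3},K\big),\\
\mathsf Y(G)=\|(G,\dz G)\|_{H^{3,0}}+\delta^{-1}\big(|(\dz G_h)_b|_{H^2}+|\un{\dz G_h}|_{H^2}+K^{-1/2}\|\dz^2G_h\|_{H^{2,0}}\big).
\end{gather*}

\begin{lemma}\label{l:coef}
With sums over $n\ge1$, we have
\begin{gather}
\sum n^2|c_n[G]|_{H^s}^2\le C\big(\delta\|G\|_{H^{s+1,0}}+\|\dz G_h\|_{H^{s,0}}\big)^2,\label{c1}\\
\Big\|\sum\dz\mathsf V_n(D,z)y_n\Big\|_{H^{s,0}}^2\le C\sum n^2|y_n|^2_{H^s},\label{c1b}\\
\sum\varpi_n|c_n[G]|_{H^2}\le C\,\mathsf Y(G),\qquad \sum_{n\le K}n|c_n[G]|_{H^2}\le CK^{3/2}\|G\|_{H^{2,0}}.\label{c2}
\end{gather}
\end{lemma}

\begin{proof}
Expanding $e^{i(m_n-n\pi)z}$ in powers of $z$ shows that $\sum|\int_0^1\phi\,e^{\pm im_nz}|^2\le C\int_0^1|\phi|^2$, uniformly in $\xi$. By duality this gives \eqref{c1b}. Next,
\[
\int_0^1\phi\cos m_nz=\un\phi\,\frac{\sin m_n}{m_n}-\frac1{m_n}\int_0^1\phi'\sin m_nz,\qquad |\sin m_n|\le\frac{\delta^2}{m_n}.
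\]
With $\phi=\widehat{G_h}$ and \eqref{en}, this gives \eqref{c1}. Integrating by parts once more for $G_h$, and once for $G_v$, we find
\[
|c_n[G]|_{H^2}\le C\delta n^{-2}\,\mathsf Y(G)\,(1+K^{1/2}a_n),\qquad \sum a_n^2\le1 .
\]
Since $\sum\delta\varpi_nn^{-2}\le C$ and $\sum(\delta\varpi_nn^{-2})^2\le C/K$, the first part of \eqref{c2} follows. The second part is a consequence of the inequalities of Cauchy--Schwarz and Bessel.
\end{proof}

\subsection{Dispersive estimates}

\begin{lemma}\label{l:str}
For all $n\ge0$,
\begin{equation}\label{st6}
\|e^{\pm it\lambda_n(|D|)}g\|_{L^6(\R\times\R^2)}\le C\nu_n^{-1/6}|g|_{H^1}.
\end{equation}
There is $c_0>0$ such that, if $n\ge1$ and $\widehat g$ is supported in $\{\delta|\xi|\le c_0n\}$, then
\begin{equation}\label{st3}
\|e^{\pm it\lambda_n(|D|)}g\|_{L^3(\R;L^6(\R^2))}\le C\nu_n^{-1/3}|g|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
In polar coordinates the wave is $\int_0^\infty e^{\pm it\lambda_n(k)}g_k(X)\,k\,dk$. The Tomas--Stein theorem for the circle \cite{Stein} states that $|g_k|_{L^6}\le Ck^{-1/3}|\widehat g(k\,\cdot)|_{L^2(\mathbb S^1)}$. We take $\lambda_n$ as variable of integration and apply the Hausdorff--Young inequality in $t$, then Minkowski's inequality. The left side of \eqref{st6} is at most
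\[
C\big\|k^{2/3}|\lambda_n'|^{-1/6}|\widehat g(k\,\cdot)|_{L^2(\mathbb S^1)}\big\|_{L^{6/5}(dk)}\le C\nu_n^{-1/6}|g|_{H^1}\|(1+k)^{-1/2}\|_{L^3(dk)} .
\]

For \eqref{st3}, put $\iota=1/(n\pi)$, $\eta=\iota\delta\xi$ and $y=\iota m_n\in[\frac12,1]$. By \eqref{disp},
\[
\frac{\lambda_n}f=\Big(1+\frac{|\eta|^2}{y^2}\Big)^{-1/2},\qquad y+\iota\arctan\frac{\iota\delta^2f^2y}{y^2+|\eta|^2}=1 .
\]
The left side of the last equation has a $y$-derivative at least $1-4/\pi^2$. So $\lambda_n/f$ is smooth in $\eta$ on $\{|\eta|\le1\}$, uniformly in $n,\delta,f$, and its Hessian at $0$ is $-y^{-2}I$. By stationary phase, the kernel of the group cut off to a small fixed ball in $\eta$ is bounded by $C(n/\delta)^2(f|t|)^{-1}=C(\nu_n|t|)^{-1}$. The $TT^*$ argument gives \eqref{st3}.
\end{proof}

\begin{prop}\label{p:disp}
Let $(\partial_t\pm i\lambda_n(|D|))c=\epsilon r$ on $[0,t_*]$, and let $\phi(\xi,z)$ satisfy $|\phi|+|\dz\phi|\le1$. Then
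\[
\av{\|\phi(D,z)c\|_{L^\infty(\cS)}}\le C(T)\,\eta_n\big(|c(0)|_{H^2}+\av{|r|_{H^2}}\big),\qquad \eta_0=\epsilon^{1/6},\quad\eta_n=(n/K)^{1/3}\ \ (n\ge1).
\]
If $n\ge1$ and $\phi$ is supported in $\{\delta|\xi|\le c_0n\}$, one can replace $\eta_n$ by $\eta_n^2$. For $n\ge1$, both bounds also hold for $\phi\cos m_nz$ and $\phi\sin m_nz$.
\end{prop}

\begin{proof}
If $n\ge1$ and $K=1$, the embedding $H^2\subset L^\infty$ is enough. Otherwise $\eta_n=(\epsilon/\nu_n)^{1/6}$. We bound the $L^\infty$ norm by $C\int_0^1(|\phi(D,z)c|_{W^{1,6}}+|\dz\phi(D,z)c|_{W^{1,6}})\,dz$. Then we use Lemma \ref{l:str}, Duhamel's formula and H\"older's inequality in time. For the last claim, write $e^{im_nz}=e^{in\pi z}e^{i(m_n-n\pi)z}$ and note that the first factor does not depend on $\xi$.
\end{proof}

\section{Long time estimates for the water waves equations}\label{s:est}

\subsection{Framework}

We use the local theory only for fixed values of the parameters. Let $\mathfrak a=1-\epsilon\un{\dz^\sigma p}$ be the Rayleigh--Taylor coefficient.

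\begin{thm}[\cite{Mel}]\label{local}
Fix $N\ge5$ and parameters satisfying \eqref{param} with $\epsilon\le1$. Let $(\zeta^0,u^0)\in H^N(\R^2)\times H^N(\cS)$ satisfy $\ns_\delta\cdot u^0=0$, $w_b^0=0$, $h\ge\frac12$ and $\mathfrak a\ge\frac12$. Then \eqref{ww} has a unique solution which is bounded in $H^N\times H^N$ and continuous in $H^{N-1}\times H^{N-1}$. Its time of existence is bounded from below in terms of the parameters and of the norm of the data.
\end{thm}

This is Theorem 3.6 of \cite{Mel}, where it is written in the Castro--Lannes variables. For fixed $\mu$, the energy used there and the norm of $H^N\times H^N$ control each other, by the div-curl estimates of \cite[Section 2]{Mel}.

\medskip
In the rest of this section we consider such a solution on $[0,t_*]$, with data satisfying \eqref{data}, and we assume that
\begin{equation}\label{boot}
\mathcal A(t):=|\zeta|_{H^{N_1}}+\sn V_{N_1}\le R\qquad\text{on }[0,t_*].
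\end{equation}
We denote by $C_R$ any constant depending only on $R,N,M,T$, and $\rho$ is taken small in terms of these numbers. The notation $O(a)$ stands for a term bounded by $C_Ra$ in the indicated norm.

\medskip
Put $w^\flat=w-\epsilon zV\cdot\nabla\zeta$ and $W=(w^\flat-z\partial_t\zeta)/h$. Incompressibility and the boundary conditions give
\begin{equation}\label{wflat}
w^\flat=-\int_0^z\nabla\cdot(hV),\qquad \partial_t\zeta=\un w^\flat,\qquad hW=-\mathcal I\nabla\cdot(hV).
\end{equation}
The material derivative is $D_t=\partial_t+\epsilon V\cdot\nabla+\epsilon W\dz$, and $W$ vanishes on both boundaries. We write $\un D_t=\partial_t+\epsilon\un V\cdot\nabla$. Since $\epsilon\dz=fZ_3$, the operators $\ns$ and $D_t-\partial_t$ are combinations of the $Z_i$ with bounded coefficients. In particular
\begin{equation}\label{low}
\sn{(w,W,\dz w,\dz W,\omega,\ns V,\partial_t\zeta)}_{N_1-1}\le C_R .
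\end{equation}

\begin{lemma}\label{l:p}
Let $\mathcal G=(\nabla\zeta+fV^\perp,0)+\epsilon V\cdot\ns u+fh^{-1}wZ_3u$. For $3\le s\le N-1$,
\begin{equation}\label{ps}
\|\nabla_\delta p\|_s+\sn{\nabla_\delta p}_{s-1}\le C_R\big(\|\mathcal G\|_s+\sn{\mathcal G}_{s-1}+|\zeta|_{H^{s+1}}\big).
\end{equation}
Moreover $\sn{(\nabla_\delta p,\partial_tu)}_{N_1-3}+\sn{\partial_t\nabla_\delta p}_{N_1-5}\le C_R$, and $|\mathfrak a-1|_{W^{1,\infty}}+|\partial_t\mathfrak a|_{L^\infty}\le C_R\epsilon$.
\end{lemma}

\begin{proof}
Let $\mathbb Q$ be the orthogonal projector of $L^2(\cS)^3$ on $\{\nabla_\delta\phi:\phi\in H^1,\ \un\phi=0\}$. It commutes with $\nabla$, and $G'=\mathbb QG$ satisfies
\[
G'_v=G_v+\delta\int_0^z\nabla\cdot(G_h-G'_h),\qquad G'_h=-\delta\int_z^1\nabla G'_v .
\]
By induction on the number of normal derivatives, $\mathbb Q$ is uniformly bounded for the norm $\|\cdot\|_s$, and then for $\|\cdot\|_s+\sn\cdot_{s-1}$.

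Write $\ns_\delta=\mathsf P\nabla_\delta$. The matrix $\mathsf P$ is a smooth function of $(z,\epsilon\zeta,\epsilon\delta\nabla\zeta)$, equal to $I$ when $\zeta=0$. Let $G=\nabla_\delta(p-\zeta)$. The field $\partial_t^\sigma u=-\mathsf PG-\mathcal G$ is divergence free and tangent to the bottom. Hence
\[
G=-\mathbb Q\big(h\mathsf P^T\mathcal G+(h\mathsf P^T\mathsf P-I)G\big).
\]
Since $h\mathsf P^T\mathsf P-I=O(\epsilon)$, a Neumann series gives \eqref{ps} for $s\le N_1-2$. The tame rule \eqref{tame} then gives it for all $s\le N-1$. We take $s=N_1-2$ and use \eqref{ww} to bound $\partial_tu$. By \eqref{wflat}, $\sn{(\partial_tw,\partial_t\mathcal G)}_{N_1-4}\le C_R$. The remaining bounds follow by differentiating the equation for $G$ in time.
\end{proof}

At the surface the momentum equation becomes
\begin{equation}\label{surf}
\un D_t\un V+f\un V^\perp+\mathfrak a\nabla\zeta=0,\qquad \mathfrak a=1+\epsilon\delta^2\un D_t\un w .
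\end{equation}
Therefore, in $H^{N_1-3}$,
\begin{equation}\label{surf2}
\partial_t\zeta=\un w+O(\epsilon),\qquad(\partial_t+fJ)\un V=-\nabla\zeta+O(\epsilon).
\end{equation}

To use Section \ref{s:lin} we set $U=(\zeta,u^\flat)$ with $u^\flat=(hV,\delta w^\flat)$. By \eqref{wflat}, $U\in\mathcal H$. A direct computation gives
\begin{equation}\label{flat}
\partial_tu^\flat+f(hV^\perp,0)+\nabla_\delta p=\epsilon F,\qquad\text{hence}\qquad \partial_tU=LU+\epsilon\mathbb P(0,F),
\end{equation}
where
\begin{align*}
F_h&=(\partial_t\zeta)V-hV\cdot\nabla V-hW\dz V-\zeta\nabla p+z\nabla\zeta\,\dz p\\
&=-\nabla\cdot(hV\otimes V)-\dz(hWV)-\zeta\nabla p+z\nabla\zeta\,\dz p,\\
F_v&=-\delta\big(V\cdot\nabla w+W\dz w+z\partial_t(V\cdot\nabla\zeta)\big)+\zeta h^{-1}\delta^{-1}\dz p .
\end{align*}

\subsection{Almost material vector fields}

The commutator of $D_t$ with $\partial_i$ contains $\epsilon(\partial_iW)\dz=f(\partial_iW)Z_3$, which is too large on the time scale $1/\epsilon$. We remove it by tilting $\partial_i$. Let $\chi_\rho$ be the Fourier projector on $\{|\xi|\le\rho^{-1/2}\}$, and set
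\[
\vartheta=\chi_\rho\mathcal I\np\cdot(hV),\qquad Y_i=\partial_i+(\partial_i\vartheta)Z_3\quad(i=1,2),\qquad Y_3=Z_3 .
\]
The function $\rho\vartheta$ approximates the vertical displacement of the particles. Indeed, \eqref{wflat} and \eqref{flat} give
\begin{equation}\label{theta}
\rho\,\partial_t\vartheta=\epsilon W+\epsilon\rho\,\mathsf r,\qquad \mathsf r=\chi_\rho\big(f\zeta W+\np\cdot\mathcal IF_h\big)-\rho^{-1}(1-\chi_\rho)W .
\end{equation}
It follows that $[D_t,Y_i]=\epsilon\sum_l\kappa_{il}Z_l$, where $\kappa_{il}=-Y_iV_l$ for $l=1,2$, $\kappa_{33}=-\dz W$, and
\begin{equation}\label{kappa}
\kappa_{i3}=\partial_i\mathsf r+(V\cdot\nabla+W\dz)\partial_i\vartheta-\partial_i\vartheta\,\dz W\qquad(i=1,2).
\end{equation}
The second expression of $F_h$ shows that $\mathcal IF_h$ contains no normal derivative of $V$. The operator $\rho^{-1}(1-\chi_\rho)$ costs two horizontal derivatives. Hence
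\[
\sn{(\vartheta,\dz\vartheta)}_{N_1-1}+\sn{\mathsf r}_{N_1-4}+\sn\kappa_{N_1-5}\le C_R .
\]
We define $Y^\beta=Y_1^{\beta_1}Y_2^{\beta_2}Y_3^{\beta_3}$ and $Q_s(g)=\frac12\sum_{|\beta|\le s}\|Y^\beta g\|_{L^2}^2$.

\begin{lemma}\label{l:tr}
Let $3\le s\le N_2$. Then $C_R^{-1}\|g\|_s^2\le Q_s(g)\le C_R\|g\|_s^2$. If $(D_t+fJ)g=fG+\epsilon H$, then
\[
\frac d{dt}Q_s(g)\le f(G,g)_s+C_R\epsilon\|g\|_s\big(\|g\|_s+\|H\|_s+\|G\|_s+\|\dz G\|_{s-1}\big).
\]
\end{lemma}

\begin{proof}
The difference $Y^\beta-Z^\beta$ is a combination of operators $Z^b$ with $|b|<|\beta|$, or with $|b|=|\beta|$ and $b_3>\beta_3$. This triangular structure gives the equivalence of the norms.

Apply $Y^\beta$ to the equation and multiply by $Y^\beta g$. The field $(V,W)$ is tangent to the boundary and has a bounded divergence, and $\|[D_t,Y^\beta]g\|_{L^2}\le C_R\epsilon\|g\|_s$. It remains to study $f(Y^\beta G,Y^\beta g)$. With the convention $\partial^\beta=0$ if $\beta_3\ne0$, we have
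\[
Y^\beta=\partial^\beta+\rho\sum_{|b|<|\beta|}a_bZ^b\dz ,
\]
where $a_b$ is a polynomial in the $Z$-derivatives of $\nabla\vartheta$, of total order at most $|\beta|-|b|-1$. Since $f\rho=\epsilon$,
\begin{equation}\label{split}
f(Y^\beta G,Y^\beta g)=f(\partial^\beta G,\partial^\beta g)+\epsilon\sum_b(a_bZ^b\dz G,Y^\beta g)+\epsilon\sum_b(\partial^\beta G,a_bZ^b\dz g).
\end{equation}
The first sum has the required bound. The second one appears only if $\beta_3=0$. In that case every monomial of $a_b$ has a horizontal derivative of $\vartheta$ as a factor, so $a_b$ vanishes on both boundaries. Thus
\begin{equation}\label{ibp}
(\partial^\beta G,a_bZ^b\dz g)=-(\partial^\beta\dz G,a_bZ^bg)-(\partial^\beta G,(\dz a_b)Z^bg).
\end{equation}
We conclude by moving one horizontal derivative from $\partial^\beta\dz G$ to $a_bZ^bg$.
\end{proof}

\subsection{A priori estimate for the shear}

The curl of the momentum equation reads
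\begin{align}
(D_t+fJ)S&=-f\delta\np w+\epsilon(\mathsf MS+\delta\mathsf b),\label{S}\\
D_t\omega&=f\dz w+\epsilon\big((\omega-f\zeta)\dz^\sigma w+\delta S^\perp\cdot\ns w\big),\label{om}
\end{align}
where $\mathsf MS=(\ns\cdot V)S-S\cdot\ns V$ and $\mathsf b=fz(\dz^\sigma w)\np\zeta-\omega(\ns)^\perp w$. We also have
\begin{equation}\label{normal}
\dz V=\delta h(S+\delta\ns w),\qquad \dz\omega=\delta h(\ns)^\perp\cdot S,\qquad \dz^2w=-\delta h^2\ns\cdot(S+\delta\ns w).
\end{equation}
The forcing terms of size $f$ in \eqref{S} and \eqref{om} limit a direct estimate to times of order $1/f$. We show that their contribution is a time derivative.

\begin{prop}\label{p:S}
We have $\|S\|_{N_2}\le C_R$ on $[0,t_*]$.
\end{prop}

\begin{proof}
We apply Lemma \ref{l:tr} to \eqref{S} with $s=N_2$. Here $\equiv$ means equality up to $O(\epsilon(1+\|S\|_s))$. From
\begin{equation}\label{diff}
\delta S=\dz V-\delta^2\nabla w-\epsilon\zeta\dz^\sigma V+\epsilon\delta^2z(\dz^\sigma w)\nabla\zeta,\qquad \omega=\np\cdot V-\epsilon z\np\zeta\cdot\dz^\sigma V,
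\end{equation}
and an integration by parts, we get
\[
-f\delta(\np w,S)_s\equiv-f(\np w,\dz V)_s\equiv-f(\np\un w,\un V)_s-f(\dz w,\omega)_s .
\]
By \eqref{normal}, $\|\dz\omega\|_{s-1}\le C_R\|S\|_s$. So the horizontal energy estimate for \eqref{om} gives $f(\dz w,\omega)_s\equiv\frac12\frac d{dt}(\omega,\omega)_s$. By \eqref{surf2},
\[
(\np\un w,\un V)_s\equiv\frac d{dt}\Big((\np\zeta,\un V)_s-\frac f2(\un V,\un V)_s\Big).
\]
Therefore $\frac d{dt}(Q_s(S)+\Gamma_s)\le C_R\epsilon(1+\|S\|_s)^2$, where
\begin{equation}\label{Gamma}
\Gamma_s=\frac12(\omega,\omega)_s+f(\np\zeta,\un V)_s-\frac{f^2}2(\un V,\un V)_s .
\end{equation}
Since $|\Gamma_s|\le C_R$, Gronwall's lemma ends the proof.
\end{proof}

By \eqref{S} we also have $\|\partial_tS\|_{N_2-1}\le C_R$. We combine these bounds with \eqref{wflat}, \eqref{normal}, their time derivatives, and the equation $\dz p=-\delta^2h(\partial_t+\epsilon V\cdot\nabla+fWZ_3)w$. This gives
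\begin{equation}\label{low2}
\|(\dz V,\partial_t\dz V,\dz\omega,\dz^2w,\dz^2W,\dz^2\vartheta)\|_{N_2-1}\le C_R\delta,\qquad \|(\dz p,\dz^2p,\dz^3p)\|_{N_2-2}\le C_R\delta^2 .
\end{equation}
In $\dz^3p$, the term containing $\dz^2V$ is handled by $\epsilon\dz^2V=fZ_3\dz V$. In particular $\|F\|_{N_2-2}\le C_R$.

\subsection{The boundary layers}

\begin{prop}\label{p:bl}
On $[0,t_*]$ we have $|S_b|_{H^6}+|\un S|_{H^6}\le C_R$ and $\|\dz S\|_3\le C_RK^{1/2}$.
\end{prop}

\begin{proof}
\emph{Step 1: the traces.} At the bottom, \eqref{S} becomes
\begin{equation}\label{Sb}
(\partial_t+\epsilon V_b\cdot\nabla+fJ)S_b=\epsilon\mathsf M_bS_b .
\end{equation}
At the surface the forcing $f\delta\np\un w$ does not vanish. However, \eqref{surf2} implies
\begin{equation}\label{ageo}
(\partial_t+fJ)(\np\zeta-f\un V)=\np\un w+O(\epsilon)\qquad\text{in }H^6 .
\end{equation}
So $S_\sharp=\un S+f\delta(\np\zeta-f\un V)$ satisfies $(\un D_t+fJ)S_\sharp=\epsilon\un{\mathsf M}S_\sharp+O(\epsilon)$. The usual estimate for transport equations gives
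\[
|(S_b,S_\sharp,\un S)|_{H^6}\le C_R,\qquad |(\partial_t+fJ)S_b|_{H^5}+|(\partial_t+fJ)S_\sharp|_{H^5}\le C_R\epsilon .
\]

\emph{Step 2: the lift.} Fix a smooth function $\varphi$ with $\varphi(0)=1$ which vanishes on $[\frac12,\infty)$. Put
\[
B=S_b\,\varphi(Kz)+S_\sharp\,\varphi(K(1-z)),\qquad g=\dz(S-B),\qquad y=1+\|\dz S\|_3 .
\]
Since $\rho K\le1$, we have
\[
K^{1/2}\|B\|_5+\sn B_5+K^{-1/2}\|\dz B\|_5\le C_R,\qquad \|\dz(D_t+fJ)B\|_3\le C_R\epsilon K^{1/2}.
\]
For the term $W\dz^2B$ we used that $Z^\beta W=O(1/K)$ on the support of $B$ when $|\beta|\le3$. This holds because $W$ vanishes on the boundary and $\rho\le1/K$.

Differentiating \eqref{S} in $z$ gives $(D_t+fJ)g=-f\delta\np\dz w+\epsilon H$, with
\[
H=\dz(\mathsf MS+\delta\mathsf b)-\dz V\cdot\nabla(S-B)-(\dz W)g-\epsilon^{-1}\dz(D_t+fJ)B .
\]
Since $\sn{(S,\dz V)}_3\le C_Ry$, we have $\|H\|_3\le C_R(y+K^{1/2})$. Lemma \ref{l:tr} yields
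\[
\frac d{dt}Q_3(g)\le I+C_R\epsilon(y^2+K),\qquad I=-f\delta(\np\dz w,g)_3 .
\]

\emph{Step 3: the Coriolis term.} The function $S-B$ vanishes at the bottom and equals $f\delta(f\un V-\np\zeta)$ at the surface. Integrating by parts, we get $I=I_1+I_2+I_3$ with
\[
I_1=f^2\delta^2(\un{\dz w},f\np\cdot\un V-\Delta\zeta)_3,\quad I_2=-f\delta(\dz^2w,\np\cdot S)_3,\quad I_3=f\delta(\dz^2w,\np\cdot B)_3 .
\]
By Step 1 and \eqref{surf2}, $\un{\dz w}=-\nabla\cdot\un V+O(\epsilon)$ and $\partial_t\nabla\cdot\un V=f\np\cdot\un V-\Delta\zeta+O(\epsilon)$. Hence
\[
I_1=-\frac{f^2\delta^2}2\frac d{dt}(\nabla\cdot\un V,\nabla\cdot\un V)_3+O(\epsilon).
\]
By \eqref{S} and \eqref{normal} we have, in $H^{3,0}$,
\begin{equation}\label{approx}
(\partial_t+fJ)S=-f\delta\np w+O(\epsilon y),\qquad \dz^2w=-\delta(\nabla\cdot S+\delta\Delta w)+O(\delta\epsilon y).
\end{equation}
Thus $f\dz^2w=\delta\partial_t\np\cdot S+O(\epsilon y)$ in $H^{2,0}$. Since $\np\cdot S$ is bounded in $H^{4,0}$,
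\[
I_2=-\frac{\delta^2}2\frac d{dt}(\np\cdot S,\np\cdot S)_3+O(\epsilon y).
\]
On the support of $B$, Step 1 gives $|S(\cdot,z)|_{H^3}\le C_R(1+K^{-1/2}y)$. By \eqref{approx}, the $H^{2,0}$ norm of $\dz^2w$ on this set is at most $C_R\delta(K^{-1/2}+K^{-1}y)$. Using \eqref{K}, we obtain
\[
|I_3|\le C_Rf\delta^2(K^{-1}+K^{-3/2}y)\le C_R\epsilon(K+K^{1/2}y).
\]
The quantities differentiated in $I_1$ and $I_2$ are bounded by $C_R$. Moreover $y^2\le C_R(K+Q_3(g))$, and $Q_3(g)\le C_RK$ at $t=0$. Gronwall's lemma gives $Q_3(g)\le C_RK$.
\end{proof}

\subsection{The Lipschitz bound}

Interpolation between Propositions \ref{p:S} and \ref{p:bl} gives only
\begin{equation}\label{crude}
\|S\|_{L^\infty}\le C_RK^{1/4}.
\end{equation}
The high order energy may grow like the exponential of $\av{\|S\|_{L^\infty}}$, so we need to remove this loss.

\begin{prop}\label{p:lip}
We have $\av{\|\nabla w^\flat\|_{L^\infty}}\le C_RK^{-1/3}$ and $\av{\|\dz V\|_{L^\infty}}\le C_R\delta$.
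\end{prop}

\begin{proof}
Let $c_n=c_n[U]$. By \eqref{flat}, $(\partial_t\pm i\lambda_n)c_n=\epsilon c_n[F]$. We have $w^\flat=\sum\mathsf w_n(D,z)c_n$. Proposition \ref{p:disp}, \eqref{e0}, \eqref{en} and Bessel's inequality give
\[
\av{\|\nabla w^\flat\|_{L^\infty}}\le C_R\Big(\eta_0+\Big(\sum_{n\ge1}n^{-2}\eta_n^2\Big)^{1/2}\Big)\le C_RK^{-1/3}.
\]

\emph{Step 1: reduction to the modes $n\le K$.} By Proposition \ref{p:bl} and \eqref{normal}, $\mathsf Y(U)\le C_R$. If $z$ belongs to an interval $[z_1,z_2]\subset[0,1]$ of length $1/K$, then
\[
|\dz(hV)(X,z)|\le K|hV(X,z_2)-hV(X,z_1)|+CK^{-1/2}\|\dz^2(hV)\|_{H^{2,0}} .
\]
The last term is $O(\delta)$. We expand the first one in modes. The geostrophic part does not contribute, and the mode $n=0$ contributes $O(\delta)$ by \eqref{e0}. The modes $n>K$ contribute at most $CK\sum_{n>K}|c_n|_{H^2}$, which is $O(\delta)$ by \eqref{c2}.

For $1\le n\le K$ we bound the difference quotient by $\|\dz\mathsf V_n(D,z)c_n\|_{L^\infty}$. Where $\delta k>c_0n$ we have $|\dz\mathsf V_n|\le Cn\le C\delta^2k^2/n$, so these frequencies contribute $O(\delta)$ after summation. Let $\pi_n$ be the Fourier projector on $\{\delta|\xi|\le c_0n\}$. It remains to prove that
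\begin{equation}\label{goal}
\delta^{-1}\sum_{1\le n\le K}\av{\|\dz\mathsf V_n(D,z)\pi_nc_n\|_{L^\infty}}\le C_R .
\end{equation}

\emph{Step 2: a normal form.} By \eqref{normal}, \eqref{low2} and Proposition \ref{p:bl},
\[
F=-(\delta h^2WS,0)+F',\qquad \mathsf Y(F')\le C_R .
\]
The first term is the vertical transport. Its norm $\mathsf Y$ would involve $\dz^2S$, so we remove it with the horizontal field $\Theta=\rho\delta\vartheta S$. By \eqref{theta} and \eqref{approx}, in $H^{2,0}$,
\[
(\partial_t+fJ)\Theta=\epsilon\big(\delta h^2WS-\delta^2\vartheta\np w+O(\delta\rho K^{1/2})\big),
\]
and $\mathsf Y(\delta^2\vartheta\np w)\le C_R$ by \eqref{low2}. Next, $(\mp i\lambda_n+fJ)\mathsf V_n=-i\xi\mathsf p_n$. So \eqref{en} gives
\[
\big|\pm i\lambda_nc_n[\Theta]-c_n[fJ\Theta]\big|_{H^2}\le Cf\delta^2n^{-2}\|\Theta\|_{H^{4,0}}\le C_R\epsilon\delta n^{-2}.
\]
Hence $c_n^\sharp=c_n+c_n[\Theta]$ solves $(\partial_t\pm i\lambda_n)c_n^\sharp=\epsilon r_n$, where
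\[
r_n=c_n[F'']+c_n[F''']+O(\delta n^{-2})\ \text{ in }H^2,\qquad \mathsf Y(F'')\le C_R,\quad \|F'''\|_{H^{2,0}}\le C_R\delta\rho K^{1/2}.
\]
Since $\rho K^2\le1$ and $\varpi_n\le n/\delta$ for $n\le K$, we deduce from \eqref{c2} that, at all times,
\[
\sum_{1\le n\le K}\Big(\varpi_n|r_n|_{H^2}+\varpi_n|c_n^\sharp|_{H^2}+\frac n\delta|c_n[\Theta]|_{H^2}\Big)\le C_R .
\]
The last term bounds the contribution of $c_n[\Theta]$ to \eqref{goal}. For $c_n^\sharp$ we use the improved bound of Proposition \ref{p:disp}. It produces the factor $\delta^{-1}n\eta_n^2=\varpi_n$, and \eqref{goal} follows.
\end{proof}

\subsection{Quasilinearization and high order estimates}

At the highest order we accept a small loss on the shear. Let $\ell=\rho^{1/8}$ and
\[
\cU=1+|\zeta|_{H^N}+\|u\|_N,\qquad \cN=\cU+\|S\|_{N-2}+\ell\|S\|_{N-1} .
\]
We also set $\cN_{N-2}=\cN$ and $\cN_{N-1}=\cN/\ell$. The weight $\ell$ is chosen so that
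\begin{equation}\label{ell}
K^{1/4}\le\ell^{-1},\qquad \delta K^{-1/3}\le\rho^{1/6}\le\ell .
\end{equation}

All the norms of order $N_2-1$ that we need are now bounded by $C_R$. By \eqref{trace}, $\sn V_{N-1}\le C_R\cN$. Then \eqref{wflat}, \eqref{ps}, \eqref{normal} and \eqref{tame} give, for $s\in\{N-2,N-1\}$,
\begin{equation}\label{high}
\begin{gathered}
\|(\dz w,\ns u,\delta\mathsf b,\nabla_\delta p)\|_{N-1}+\sn{(V,w,W,\partial_t\zeta,\mathcal IF_h)}_{N-1}\le C_R\cN,\\
\sn{(\dz w,\dz W,\dz\vartheta,\ns V,\ns w,\nabla_\delta p)}_{N-2}\le C_R\cN,\\
\delta^{-1}\|\dz V\|_s+\|\dz\omega\|_{s-1}\le C_R\cN_s,\\
\|\omega\|_{N-1}+\sn\vartheta_{N-1}\le C_R\,\cU,\qquad |\un u|_{H^{N-1}}^2\le C_R\,\cU\cN .
\end{gathered}
\end{equation}

The energy identities below use the full regularity of the solution. They are justified, for fixed parameters, by Friedrichs mollifiers, whose commutators with the coefficients tend to zero in $L^2$. We use them in integrated form.

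\begin{prop}\label{p:hS}
On $[0,t_*]$ we have $\cN(t)^2\le C_R\big(\cU(t)^2+\epsilon\int_0^t\cN^2\big)$.
\end{prop}

\begin{proof}
We repeat the proofs of Lemma \ref{l:tr} and Proposition \ref{p:S} with $s\in\{N-2,N-1\}$, $g=S$ and $G=-\delta\np w$. We check that every error is $O(\epsilon\cN_s^2)$. By \eqref{high},
\[
\|S\|_s\le C_R\big(Q_s(S)^{1/2}+\cU\big),\qquad \|G\|_s+\|\dz G\|_{s-1}\le C_R\cN .
\]

\emph{The source terms.} The factors of $\epsilon$ in \eqref{S} and \eqref{om} are $O(\cN_s)$ in $\|\cdot\|_s$. This follows from \eqref{tame} and \eqref{high}, except when $N-1$ derivatives fall on the coefficient of $S$. In that case we use \eqref{crude} and \eqref{ell}. The errors coming from \eqref{diff} and from $[\partial^\gamma,D_t]\omega$ are controlled directly by \eqref{high}.

\emph{The commutators $[D_t,Y^\beta]S$.} We have $\sn{\kappa_{il}}_{N-2}\le C_R\cN$, except for the coefficients \eqref{kappa}. For these we claim that
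\begin{equation}\label{kap2}
\sn{\kappa_{i3}}_{N-4}\le C_R\cN,\qquad \sn{\kappa_{i3}}_{N-2}\le C_R\rho^{-1}K^{-1/2}\cN .
\end{equation}
The first bound follows from \eqref{high}. In the second one, the terms containing $\chi_\rho$ lose one derivative, which costs $\rho^{-1/2}\le\rho^{-1}K^{-1/2}$. For the remaining term, $W=w-z\un w+O(\epsilon\cN)$ in $\sn\cdot_{N-1}$. Since $\|w\|_{N-1}+\delta\|w\|_N\le C_R\cN$, we have
\[
\|(1-\chi_\rho)w\|_{N-1}\le C_R\min(1,\rho^{1/2}/\delta)\,\cN=C_R\cN/K .
\]
By \eqref{agmon}, $\sn{(1-\chi_\rho)W}_{N-1}\le C_RK^{-1/2}\cN$, and \eqref{kap2} is proved.

Now consider a term of $[D_t,Y^\beta]S$ in which $\kappa_{i3}$ receives at least $N-3$ derivatives. Then $S$ receives at most two, and one of them is $Z_3$. This factor is bounded in $L^2_zL^\infty_X$ by $C\rho\|\dz S\|_3\le C_R\rho K^{1/2}$, which compensates the loss in \eqref{kap2}. Thus $\|[D_t,Y^\beta]S\|_{L^2}\le C_R\epsilon\cN_s$.

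\emph{The terms \eqref{split}.} The argument \eqref{ibp} uses $\nabla a_b$ and $\dz a_b$. They are controlled by \eqref{high} unless $|\beta|=N-1$ and $b=0$. In that case we do not integrate by parts, and write
\[
|(\partial^\beta G,a_0\dz S)|\le C\|G\|_{N-1}\sn{a_0}_0\|\dz S\|_2\le C_RK^{1/2}\cN^2\le C_R\cN_{N-1}^2 .
\]

\emph{The surface term.} For $|\gamma|\le s$ let $\zeta_\gamma=\partial^\gamma\zeta$ and $v_\gamma=\partial^\gamma\un V+\epsilon\delta^2(\partial^\gamma\un w)\nabla\zeta$. We differentiate \eqref{surf} and the kinematic condition. Since $\delta^2\un D_t\un w=-\un{\dz^\sigma p}$ is $O(\cN)$ in $H^{N-2}$, we get, in $L^2$,
\begin{gather*}
\un D_tv_\gamma+fv_\gamma^\perp+\nabla\zeta_\gamma=O(\epsilon\cN),\\
\un D_t\np\zeta_\gamma-\np(\partial^\gamma\un w-\epsilon\,\partial^\gamma\un V\cdot\nabla\zeta)=O(\epsilon\cN).
\end{gather*}
By the duality between $H^{1/2}$ and $H^{-1/2}$,
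\[
\frac d{dt}\Big((\np\zeta_\gamma,v_\gamma)-\frac f2(v_\gamma,v_\gamma)\Big)=(\np\partial^\gamma\un w,\partial^\gamma\un V)+O\big(\epsilon\cN^2+\epsilon|\un u|_{H^{s+1/2}}^2\big).
\]
The trace theorem gives $|\un u|_{H^{s+1/2}}\le C(\|u\|_{s+1}+\|\dz u\|_s)\le C_R\cN_s$.

\emph{Conclusion.} Let $\Gamma_s'$ be \eqref{Gamma} with $\partial^\gamma\un V$ replaced by $v_\gamma$. We have shown that $\frac d{dt}(Q_s(S)+\Gamma_s')\le C_R\epsilon\cN_s^2$, and $|\Gamma_s'|\le C_R\,\cU\cN$ by \eqref{high}. We multiply the inequality for $s=N-1$ by $\ell^2$, add the other one and integrate. This gives $\cN^2\le C_R(\cU\cN+\epsilon\int_0^t\cN^2)$, and the result follows.
\end{proof}

\begin{thm}\label{t:high}
Under \eqref{boot}, $\cN\le C_R$ on $[0,t_*]$.
\end{thm}

\begin{proof}
Let $\alpha\in\mathbb N^2$ with $|\alpha|=N$. We use the good unknown $\dot g=\partial^\alpha g-(\partial^\alpha\sigma)\dz^\sigma g$ and the symmetric commutator $[\partial^\alpha,a,g]=\partial^\alpha(ag)-a\partial^\alpha g-g\partial^\alpha a$. Applying $\partial^\alpha$ to $\partial_ig=\partial_i^\sigma g+(\partial_i\sigma)\dz^\sigma g$, one finds that the good unknown of $\partial_i^\sigma g$ is $\partial_i^\sigma\dot g-\mathcal C_i(g)$, where
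\[
\mathcal C_i(g)=[\partial^\alpha,\partial_i\sigma,\dz^\sigma g]-h^{-1}(\partial_i\sigma)[\partial^\alpha,\dz\sigma,\dz^\sigma g].
\]
Hence
\[
\left\{\begin{aligned}
&D_t\dot u+f(\dot V^\perp,0)+\ns_\delta\dot p=r_1,\qquad \ns_\delta\cdot\dot u=r_2,\\
&\un D_t\partial^\alpha\zeta=\un{\dot w}-\epsilon\un{\dot V}\cdot\nabla\zeta+r_3,\qquad\un{\dot p}=\mathfrak a\,\partial^\alpha\zeta,\qquad \dot w_b=0 ,
\end{aligned}\right.
\]
where, with a sum over $i=1,2$,
\begin{align*}
r_1={}&-\epsilon\dot u\cdot\ns_\delta u-\epsilon[\partial^\alpha,V_i,\partial_i^\sigma u]-\epsilon[\partial^\alpha,w,\dz^\sigma u]\\
&+\mathcal C_t(u)+\epsilon V_i\,\mathcal C_i(u)+\epsilon w\,\mathcal C_z(u)+\big(\mathcal C_1(p),\mathcal C_2(p),\delta^{-1}\mathcal C_z(p)\big),\\
r_2={}&\mathcal C_i(V_i)+\mathcal C_z(w),\\
r_3={}&\epsilon\,\partial^\alpha\zeta\,\big(\un{\dz^\sigma w}-\epsilon\nabla\zeta\cdot\un{\dz^\sigma V}\big)-\epsilon[\partial^\alpha,\un V_i,\partial_i\zeta].
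\end{align*}
Let $E_\alpha=\frac12(h\dot u,\dot u)+\frac12(\mathfrak a\partial^\alpha\zeta,\partial^\alpha\zeta)$. Green's formula and Lemma \ref{l:p} give
\[
\frac d{dt}E_\alpha=(hr_1,\dot u)+(hr_2,\dot p)+(\mathfrak ar_3,\partial^\alpha\zeta)+O(\epsilon\cN^2).
\]
In $L^2$ we have $\dot u=\partial^\alpha u+O(\epsilon\cN)$ and $h\dot p=\partial^\alpha p+O(\epsilon\cN)$. By \eqref{high}, all the terms of $r_1,r_2,r_3$ are $O(\epsilon\cN)$ in $L^2$, with two exceptions. The first is $\epsilon\dot w\,\dz^\sigma V$. The second consists of the terms in which $N-1$ derivatives fall on $\dz V$; this factor is $O(\delta\cN/\ell)$.

In $r_1$, the coefficient of such a factor is $\epsilon$ times a horizontal derivative of $w^\flat-z\un w^\flat$, up to a constant factor and to $O(\epsilon^2)$. Therefore
\[
\|r_1\|_{L^2}\le C_R\epsilon\,\mathfrak b\,\cN,\qquad \mathfrak b=1+\delta^{-1}\|\dz V\|_{L^\infty}+\delta\ell^{-1}\|\nabla w^\flat\|_{L^\infty},
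\]
and $\av{\mathfrak b}\le C_R$ by Proposition \ref{p:lip} and \eqref{ell}.

In $r_2$ the coefficient is not small, and we integrate by parts. We have $r_2=\epsilon\dz\mathsf c+O(\epsilon\cN)$, where $\mathsf c$ is a sum of terms $z\,\partial_l\nabla\zeta\cdot\partial^\gamma V$ with $|\gamma|=N-1$. So $\|\mathsf c\|_{H^{1,0}}+|\un{\mathsf c}|_{L^2}+\epsilon\|\dz\mathsf c\|_{L^2}\le C_R\cN$, and
\[
(\dz\mathsf c,\partial^\alpha p)=(\un{\mathsf c},\partial^\alpha\zeta)-(\mathsf c,\partial^\alpha\dz p)=O(\cN^2)
\]
after moving one horizontal derivative to $\mathsf c$.

Thus $\frac d{dt}E_\alpha\le C_R\epsilon\,\mathfrak b\,\cN^2$. Moreover
\[
\|u\|_N\le C\|u\|_{H^{N,0}}+\rho\|\dz u\|_{N-1}\le C\|u\|_{H^{N,0}}+C_R\rho^{7/8}\cN .
\]
It follows that $\cU^2\le C_R(1+\rho\cN^2+\epsilon\int_0^t\mathfrak b\,\cN^2)$. We insert this in Proposition \ref{p:hS}, absorb $\rho\cN^2$, and apply Gronwall's lemma.
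\end{proof}

\section{The quasi-geostrophic equation}\label{s:qg}

\subsection{The limit problem}

Let $U^0=U(0)$ and $U_{QG}=(f\psi,\np\psi,0)$. Since $v\cdot\nabla\psi=0$, Equation \eqref{qg} is equivalent to
\begin{equation}\label{qg2}
\partial_\tau U_{QG}+\Pi(v\cdot\nabla U_{QG})=0,\qquad U_{QG}(0)=\Pi U^0 .
\end{equation}
The following result is classical. We recall its proof because we need uniformity in $f$.

\begin{lemma}\label{l:qg}
Equation \eqref{qg2} has a unique global solution in $H^N$, and $|U_{QG}|_{H^N}\le C(N,M,T)$ on $[0,T]$.
\end{lemma}

\begin{proof}
The projector $\Pi$ is orthogonal and commutes with derivatives. As for the Euler equations, we get a local solution with constant $L^2$ norm and $\frac d{d\tau}|U_{QG}|_{H^N}\le C|\nabla U_{QG}|_{L^\infty}|U_{QG}|_{H^N}$. The symbol of $q\mapsto\nabla U_{QG}$ is of order zero on $\{|\xi|\ge1\}$, uniformly in $f\le1$. Hence
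\[
|\nabla U_{QG}|_{L^\infty}\le C\big(1+|U_{QG}|_{L^2}+|q|_{L^\infty}\log(e+|U_{QG}|_{H^N})\big).
\]
Since $|q|_{L^\infty}$ is conserved, the result follows.
\end{proof}

\subsection{Rigorous derivation}

We prove points (i) and (ii) of Theorem \ref{main} together with the following statement.

\begin{thm}\label{full}
Under the assumptions of Theorem \ref{main},
\begin{equation}\label{conv}
\sup_{t\le T/\epsilon}\big\|U(t)-U_{QG}(\epsilon t)-e^{tL}(I-\Pi)U^0\big\|_{H^{N-10,0}}\le C\,\Ro^{1/18}.
\end{equation}
\end{thm}

\begin{proof}
We first assume \eqref{boot} on $[0,t_*]$. By Theorem \ref{t:high}, \eqref{high} and \eqref{ww}, the quantities $U$, $F$ and $\delta^{-1}\dz(hV)$ are $O(1)$ in $H^{N-2,0}$. We split
\[
U=U_G+U_{\rm osc},\qquad U_G=\Pi U=(\zeta_G,V_G,0),\qquad U_{\rm osc}=\sum e_n(D,z)c_n .
\]

\emph{Step 1: the waves disperse.} Let $d(t)=\sum_{|\gamma|\le N_1+2}\|\partial^\gamma(U_{\rm osc},LU_{\rm osc})\|_{L^\infty}$, and let $n_0\ge0$ be an integer. We use Proposition \ref{p:disp} and Bessel's inequality for $n\le n_0$, and \eqref{c1} for $n>n_0$. This requires at most $N_1+7\le N-2$ derivatives and gives
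\[
\av d\le C_R\big(\epsilon^{1/6}+n_0^{5/6}K^{-1/3}+\delta(1+n_0)^{-1/2}\big).
\]
We choose $n_0=0$ or $n_0=\lfloor K^{1/4}\rfloor$. Since $\min(\delta,K^{-1/8})\le(\delta/K)^{1/9}\le\rho^{1/18}$, we obtain
\begin{equation}\label{osc}
\av d\le C_R\rho^{1/18}.
\end{equation}

\emph{Step 2: the balanced part.} Let $F_G=(-V_G\cdot\nabla V_G-\zeta_G\nabla\zeta_G,0)$. By \eqref{wflat}, $w^\flat$, $\partial_t\zeta$ and $hW$ depend only on $U_{\rm osc}$. By \eqref{flat} and the relation $fV_G^\perp=-\nabla\zeta_G$, the quantities $\partial_tu^\flat$ and $\nabla_\delta p-(\nabla\zeta_G,0)$ are combinations of components of $U_{\rm osc}$ and $LU_{\rm osc}$, up to $O(\epsilon)$ in $H^{N-2,0}$. The expression of $F$ then shows that
\begin{equation}\label{FG}
\|F-F_G\|_{H^{N_1,0}}\le C_R(\epsilon+d).
\end{equation}
Since $\Pi$ vanishes on horizontal gradients and $V_G\cdot\nabla\zeta_G=0$, we have $\Pi(0,F_G)=-\Pi(V_G\cdot\nabla U_G)$. So $U_G$ solves \eqref{qg2} in the slow time, with an error $O(\rho^{1/18})$ in $L^1_\tau H^{N_1}$. Both $U_G$ and $U_{QG}$ are bounded in $H^{N_1+1}$. The energy estimate for their difference gives
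\begin{equation}\label{slow}
|U_G(t)-U_{QG}(\epsilon t)|_{H^{N_1}}\le C_R\rho^{1/18}.
\end{equation}

\emph{Step 3: the waves are linear.} By Duhamel's formula, \eqref{osc} and \eqref{FG}, it is enough to estimate
\[
y_n(t)=\epsilon\int_0^te^{\mp i(t-t')\lambda_n}c_n[F_G](t')\,dt' .
\]
The field $F_G$ does not depend on $z$. So $c_n[F_G]$ is obtained from it by a Fourier multiplier of size $|\int_0^1\mathsf V_n\,dz|$. This is at most $1$ for $n=0$ and at most $C\delta^2/n^2$ for $n\ge1$. As $F_G$ is quadratic, it is bounded in $W^{N_1+1,6/5}(\R^2)$. The dual form of \eqref{st6} gives
\[
\sum_n|y_n|_{H^{N_1}}\le C_R\Big(\epsilon^{1/6}+\sum_{n\ge1}\Big(\frac{\rho n^2}{\delta^2}\Big)^{1/6}\frac{\delta^2}{n^2}\Big)\le C_R\rho^{1/6}.
\]
With \eqref{slow}, this proves \eqref{conv} on $[0,t_*]$ with a constant $C_R$.

\emph{Step 4: the choice of $R$.} Let $V_{\rm lin}$ be the horizontal velocity of $e^{tL}(I-\Pi)U^0$. The group preserves each norm $|c_n|_{H^s}$. By \eqref{e0}, \eqref{c1} and \eqref{c1b}, $\|(V_{\rm lin},\dz V_{\rm lin})\|_{H^{N_1,0}}\le C(N,M)$.

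The function $hV-v-V_{\rm lin}$ is $O(\rho^{1/18})$ in $H^{N_1,0}$, and its $z$-derivative is $O(1)$. So it is $O(\rho^{1/36})$ in $L^\infty_zH^{N_1}$. Also, by \eqref{agmon},
\[
\sn{Z_3V}_{N_1-1}\le C\rho^{1/2}\|\dz V\|_{N_1}\le C_R\rho^{1/2}.
\]
With Lemma \ref{l:qg}, we conclude that
\[
\mathcal A(t)\le C_0+C_R\rho^{1/36}\qquad\text{on }[0,t_*],
\]
where $C_0=C_0(N,M,T)$ does not depend on $R$. We may assume that $\mathcal A(0)\le C_0$. We take $R=C_0+2$, and then $\rho_0$ so small that $C_R\rho_0^{1/36}\le1$ and that $h,\mathfrak a\ge\frac12$ under \eqref{boot}.

Since $\mathcal A$ is continuous, \eqref{boot} holds as long as the solution exists in $[0,T/\epsilon]$. Theorem \ref{t:high} then bounds $|\zeta|_{H^N}+\|u\|_{H^N(\cS)}$ by $C_R\rho^{-N}$. By Theorem \ref{local} the solution extends up to $T/\epsilon$. This proves Theorem \ref{full}. Point (i) of Theorem \ref{main} follows from Theorem \ref{t:high} and Proposition \ref{p:lip}. Point (ii) follows from \eqref{osc} and \eqref{slow}.
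\end{proof}

\subsection{The shear in shallow water}

\begin{proof}[Proof of Theorem \ref{main} (iii)]
Now $K\le C$ and $\delta\le C\rho^{1/2}$, so $\|\dz S\|_3\le C$. Let $\widetilde S=S+f\delta z(\np\zeta-f\un V)$. By \eqref{S} and \eqref{ageo}, in $H^{2,0}$,
\[
(\partial_t+fJ)\widetilde S=-f\delta\np(w-z\un w)+\epsilon(\mathsf MS-V\cdot\nabla S-W\dz S)+O(\epsilon\delta).
\]
By \eqref{approx}, $w-z\un w=-\mathsf G\dz^2w=\delta\mathsf G\nabla\cdot S+O(\delta\rho^{1/2})$ in $H^{3,0}$. We use \eqref{osc} and \eqref{slow} to replace $V$ by $v$ and to drop $W$. In the slow time we get
\[
(\partial_\tau+\rho^{-1}J+\mathcal L)\widetilde S=r,\qquad \mathcal LS=v\cdot\nabla S+S\cdot\nabla v+\frac\mu\rho\,\mathsf G\np\nabla\cdot S,
\]
with $r=O(\rho^{1/18})$ in $L^1_\tau H^{2,0}$.

Write $\mathcal L=\mathcal L_++\mathcal L_-$ with $\mathcal L_\pm=\frac12(\mathcal L\mp J\mathcal LJ)$. The operator $\mathcal L_-$ anticommutes with $J$, while
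\[
\mathcal L_+=v\cdot\nabla+\frac12\Big(\Delta\psi+\frac\mu\rho\,\mathsf G\Delta\Big)J
\]
commutes with $J$ and is skew-adjoint. Equation \eqref{ybj} is $\partial_\tau A+\mathcal L_+A=0$. On each mode $\sin n\pi z$ it is a linear Schr\"odinger equation with smooth coefficients, so it defines a unitary evolution in $L^2(\cS)$.

Since $\widetilde S$ is bounded in $H^{4,0}$, the function $S'=\widetilde S-\frac\rho2J\mathcal L_-\widetilde S$ satisfies
\[
(\partial_\tau+\rho^{-1}J+\mathcal L_+)S'=O(\rho^{1/18})\quad\text{in }L^1_\tau L^2,\qquad S'-S=O(\rho^{1/2})\quad\text{in }L^\infty_\tau L^2 .
\]
The $L^2$ estimate for $S'-e^{-\tau J/\rho}A$ ends the proof.
\end{proof}

\appendix
\section{Useful estimates}\label{app}

The constants below do not depend on $\rho\in(0,1]$.

\begin{lemma}
We have $\|g\|_{L^\infty}\le C\sn g_2$, $\sn{\mathcal Ig}_s+\sn{\int_0^zg}_s\le C\|g\|_s$, and
\begin{gather}
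\sn g_s^2\le C\|g\|_s\big(\|g\|_s+\|\dz g\|_s\big)\le C\rho^{-1}\|g\|_{s+1}^2,\label{agmon}\\
\sn g_s^2\le C\|g\|_{s+1}\big(\|g\|_{s+1}+\|\dz g\|_{s-1}\big)\qquad(s\ge1).\label{trace}
\end{gather}
\end{lemma}

\begin{proof}
The first bound is the embedding $H^2(\R^2)\subset L^\infty$. Next,
\[
\sup_z|Z^\beta g|^2_{L^2}\le\|Z^\beta g\|_{L^2}^2+2\int_0^1|(Z^\beta g,\dz Z^\beta g)_{L^2(\R^2)}|\,dz .
\]
This gives \eqref{agmon} and the bounds on the primitives. For \eqref{trace}, let $|\beta|=s$. If $Z^\beta$ contains a horizontal derivative, we move it from the second factor to the first. Otherwise $\|Z^\beta g\|_{L^2}\le\rho\|\dz g\|_{s-1}$ and $\|\dz Z^\beta g\|_{L^2}\le\rho^{-1}\|g\|_{s+1}$.
\end{proof}

\begin{lemma}
For $s\ge2$, $\|gg'\|_s\le C\sn g_s\|g'\|_s$. For $s\le N$,
\begin{equation}\label{tame}
\|gg'\|_s\le C\sn g_{N_2-1}\|g'\|_s+C\min\big(\sn g_s\|g'\|_{N_2-1},\ \|g\|_s\sn{g'}_{N_2-1}\big).
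\end{equation}
Both bounds remain true if $\|\cdot\|$ is replaced by $\sn\cdot$ everywhere.
\end{lemma}

\begin{proof}
We apply Leibniz's rule at fixed $z$. For the first bound we use $H^a\cdot H^b\subset L^2(\R^2)$ when $a,b\ge0$ and $a+b\ge2$. For the second one, one of the two factors receives at most $N/2$ derivatives. We bound it in $L^\infty(\R^2)$, which is possible since $N/2+2\le N_2-1$.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{BMN} A. Babin, A. Mahalov and B. Nicolaenko. Regularity and integrability of 3D Euler and Navier--Stokes equations for rotating fluids. \emph{Asymptot. Anal.} 15 (1997).

\bibitem{CL} A. Castro and D. Lannes. Well-posedness and shallow-water stability for a new Hamiltonian formulation of the water waves equations with vorticity. \emph{Indiana Univ. Math. J.} 64 (2015).

\bibitem{CDGG} J.-Y. Chemin, B. Desjardins, I. Gallagher and E. Grenier. \emph{Mathematical Geophysics}. Oxford University Press, 2006.

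\bibitem{DDM} V. Duch\^ene, A. Duran and K. Msheik. Three-scale singular limits with applications to rapidly rotating fluids and the hyperbolization of dispersive systems. arXiv:2606.01913.

\bibitem{Dutrifoy} A. Dutrifoy. Examples of dispersive effects in non-viscous rotating fluids. \emph{J. Math. Pures Appl.} 84 (2005).

\bibitem{EM} P. Embid and A. Majda. Averaging over fast gravity waves for geophysical flows with arbitrary potential vorticity. \emph{Comm. Partial Differential Equations} 21 (1996).

\bibitem{Fradin} T. Fradin. Free-surface Euler equations with density variations, and shallow-water limit. arXiv:2507.06889.

\bibitem{FM} T. Fradin and B. Melinand. Large-time existence for the gravity water waves equations. arXiv:2611.32994.

\bibitem{FLM} M. Fujii, Y. Li and P. Mu. Incompressible and fast rotation limits for 3D compressible rotating Euler system with general initial data. arXiv:2504.17290.

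\bibitem{GP} D. Ginsberg and F. Pusateri. Long time regularity for 3d gravity waves with vorticity. arXiv:2401.10096.

\bibitem{GPW} Y. Guo, B. Pausader and K. Widmayer. Global axisymmetric Euler flows with rotation. \emph{Invent. Math.} 231 (2023).

\bibitem{KLT} Y. Koh, S. Lee and R. Takada. Strichartz estimates for the Euler equations in the rotational framework. \emph{J. Differential Equations} 256 (2014).

\bibitem{MR} N. Masmoudi and F. Rousset. Uniform regularity and vanishing viscosity limit for the free surface Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.} 223 (2017).

\bibitem{Mel} B. Melinand. Coriolis effect on water waves. arXiv:1511.07407.

\bibitem{Mel2} B. Melinand. Long wave approximation for water waves under a Coriolis forcing and the Ostrovsky equation. arXiv:1603.08782.

\bibitem{Pedlosky} J. Pedlosky. \emph{Geophysical Fluid Dynamics}. Springer, 1987.

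\bibitem{RT} X. Ren and G. Tian. Global solutions to the Euler--Coriolis system. arXiv:2405.18390.

\bibitem{Reznik14} G. M. Reznik. Geostrophic adjustment with gyroscopic waves: stably neutrally stratified fluid without the traditional approximation. \emph{J. Fluid Mech.} (2014).

\bibitem{Reznik17} G. M. Reznik. Wave boundary layers in rotating stratified fluid and near-inertial oscillations. \emph{J. Fluid Mech.} (2017).

\bibitem{RZB} G. M. Reznik, V. Zeitlin and M. Ben Jelloul. Nonlinear theory of geostrophic adjustment. Part 1. Rotating shallow-water model. \emph{J. Fluid Mech.} 445 (2001).

\bibitem{Schochet} S. Schochet. Singular limits in bounded domains for quasilinear symmetric hyperbolic systems having a vorticity equation. \emph{J. Differential Equations} 68 (1987).

\bibitem{Stein} E. M. Stein. \emph{Harmonic Analysis}. Princeton University Press, 1993.

\bibitem{YBJ} W. R. Young and M. Ben Jelloul. Propagation of near-inertial oscillations through a geostrophic flow. \emph{J. Marine Res.} 55 (1997).

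\end{thebibliography}
}

\end{document}
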